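\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title{Canonical neighborhoods without noncollapsing for solutions to the Ricci flow on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper removes the noncollapsing hypothesis from the analysis of high curvature regions of the Ricci flow in dimension 3. Take any sequence of complete solutions, each with bounded curvature, and any points $(y_i,t_i)$ at which the scalar curvature satisfies $t_iR(y_i,t_i)\to\infty$. We show that the dilations about these points subconverge, on the time interval $(-\infty,0)$, to a complete ancient solution with nonnegative sectional curvature. Nothing is assumed about volumes, about the initial metrics, or about the curvature at any other point. Behind this is an estimate with universal constants. At scales much smaller than $\sqrt t$, the scalar curvature at one point controls the curvature on arbitrarily large regions at earlier times, by essentially the bound which Hamilton's Harnack inequality gives for ancient solutions.

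In Hamilton's singularity theory the points of dilation are chosen so that their curvature is almost maximal. Perelman \cite[Theorem 12.1]{P} showed that arbitrary points of high curvature may be used if the solution is $\kappa$-noncollapsed. His constants depend on $\kappa$, which can degenerate at infinite time, at spatial infinity, or along a sequence of solutions. Chow, Glickenstein and Lu \cite{CGL} classified collapsed limits under the assumption that the points are \emph{dilatable}, meaning that the curvature is already known to be bounded at bounded distance. They also suggested combining the methods of Perelman and Fukaya. We carry this out, and find that dilatability is automatic at negative times.

Our second result holds at all scales up to $\sqrt t$. If a solution has bounded curvature on one parabolic ball and is sufficiently collapsed there, then at earlier times its curvature is bounded on much larger balls. The closest earlier result is due to Bamler \cite[Result IV]{BA}. It assumes in addition that the universal cover is noncollapsed, which excludes the cigars that are the main difficulty here. Bamler also proved that a fixed closed solution has no Type IIb singularity \cite{B}. Thus the new cases are noncompact solutions, and sequences of closed solutions without a uniform lower volume bound.

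The proof begins with Perelman's induction on the scale. At the first place where curvature becomes unbounded, Perelman finds necks. In the collapsed case we find instead, by means of the virtual limit of \cite{CGL}, the tips of smaller and smaller cigars. Each such tip closes off a thin tube. The maximum principle shows that the tube was much longer a short time before, and hence that it widens extremely slowly. It therefore cannot connect an arbitrarily small tip to a region of fixed size.

We classify the limit only when it is collapsed and noncompact. We write RF for Ricci flow.

\section{Dilations about arbitrary points and times}

\subsection{Definitions and statements}

A \textbf{solution} is a complete RF with bounded curvature on a connected orientable 3-manifold, defined on a compact time interval. The curvature estimates below extend to the nonorientable case by passing to the double cover. The \textbf{age} of a time is the time elapsed since the initial time. We write $d_s$, $B_s(x,r)$ and $S_s(x,r)$ for distances, balls and spheres at time $s$, and $\square=\partial_s-\Delta$. The \textbf{dilation} of $g$ about time $t$ at scale $r$ is $r^{-2}g(t+r^2s)$.

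\begin{definition}
A triple $(y,t,r)$ is \textbf{admissible} if $R(y,t)\le r^{-2}$. It is \textbf{$A$-good} if $t$ has age at least $Ar^2$ and
\[
R(x,t-\sigma r^2)\le\Big(1+\frac1A\Big)r^{-2}\exp\frac{d^2}{2\sigma r^2}
\]
whenever $A^{-1}\le\sigma\le A$ and $d=d_{t-\sigma r^2}(x,y)\le Ar$.
\end{definition}

\begin{theorem}\label{main}
For every $A\ge1$ there is $\delta>0$ such that, in any solution with initial time $0$, every admissible triple $(y,t,r)$ with $r^2\le\delta t$ is $A$-good.
\end{theorem}

\begin{definition}
Let $(M_i,g_i(s),p_i)$ be pointed solutions and let $I$ be an open interval. In (i) and (ii), $J$ ranges over the compact subintervals of $I$, $\rho$ ranges over $(0,\infty)$, and the bounds are independent of $i$.

(i) The sequence is \textbf{bounded at bounded distance} on $I$ if $R$ is bounded on each set $\bigcup_{s\in J}B_s(p_i,\rho)\times\{s\}$.

(ii) It has \textbf{bounded geometry} on $I$ if, in addition, $R$ is bounded on each set $B_s(p_i,\rho)\times J$ with $s\in I$.
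\end{definition}

By (\ref{pinch}) below and Shi's estimates, a sequence satisfying (ii) whose ages tend to infinity has almost nonnegative sectional curvatures in the sense of \cite[\S2.1]{CGL}.

\begin{theorem}\label{limits}
Let $(y_i,t_i,r_i)$ be admissible triples in solutions with initial time $0$, and suppose $t_i/r_i^2\to\infty$. Then the dilations about $t_i$ at scale $r_i$, based at $y_i$, have bounded geometry on $(-\infty,0)$. A subsequence converges to a complete ancient limit with nonnegative sectional curvature and
\[
R(x,s)\le\exp\frac{d_s(x,y)^2}{2|s|}.
\]
Either the limit is a 3-manifold and the convergence is smooth, or the subsequence collapses and converges as in \S\ref{fukaya}. A collapsed limit is compact, or flat, or a quotient of the product of the cigar and a line in which the axis is collapsed to a point.
\end{theorem}

\begin{theorem}\label{collapse}
For every $A\ge2$ there are $w>0$ and $K<\infty$ with the following property. In a solution with initial time $0$, suppose that $r^2\le t/4$, that $|Rm|\le r^{-2}$ on $B_t(y,r)\times[t-r^2,t]$, and that $\vol B_t(y,r)\le wr^3$. Then $|Rm|\le Kr^{-2}$ on $B_s(y,Ar)$ at every time $s\in[t-r^2/2,\,t-r^2/A]$.
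\end{theorem}

\begin{remark}
The final time cannot be included in any of these theorems. Take the product of a line and a very thin cigar whose tip is at distance $2r$ from $y$ at time $t$.
\end{remark}

To avoid repeated passage to subsequences we fix a nonprincipal ultrafilter. In the proofs, limits and the phrases ``bounded'' and ``for large $i$'' refer to it.

\subsection{Results which we quote}

\textbf{F1. Pinching} (\cite[Theorem 4.1]{H99}, \cite{CXZ}). At age $t$ we have, for every $\eta>0$,
\begin{equation}\label{pinch}
R\ge-\frac3{2t},\qquad \sec\ge-\eta R-\frac{C_\eta}t,\qquad |Rm|\le C\Big(R+\frac2t\Big).
\end{equation}
In particular, limits have nonnegative curvature when the ages tend to infinity.

\textbf{F2. Distances} (\cite[Lemma 8.3]{P}). If $Rc\le k$ on $B_s(x,r)$, then $\square d_s(x,\cdot)\ge-C(kr+r^{-1})$ outside this ball, in the barrier sense. If also $Rc\le k$ on $B_s(x',r)$, then $\frac{d}{ds}d_s(x,x')\ge-C(kr+r^{-1})$.

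\textbf{F3. The noncollapsed estimate} (\cite[Theorem 12.2]{P}, in the form of \cite[Theorem 53.1]{KL}). For every $D$ there is $K$ with the following property. Suppose that $s$ has age at least $Kr^2$, that $|Rm|\le\frac13r^{-2}$ on $B_{s-r^2}(p,r)\times[s-r^2,s]$, and that $\vol B_{s-r^2}(p,r)\ge r^3/D$. Then $R\le Kr^{-2}$ on $B_s(p,Dr)$.

\textbf{F4. The Harnack inequality} (\cite{H93}). A complete RF on $(\alpha,\beta)$ with nonnegative curvature operator, bounded on compact time intervals, satisfies Hamilton's trace Harnack inequality. Integration gives, for $s<s'$,
\begin{equation}\label{harnack}
R(x,s)\le\frac{s'-\alpha}{s-\alpha}\,R(x',s')\exp\frac{d_s(x,x')^2}{2(s'-s)}.
\end{equation}
The first factor is $1$ if $\alpha=-\infty$.

\textbf{F5. Uniqueness} (\cite[Theorem 1.1]{C}). Two complete RFs starting from the same metric of bounded nonnegative sectional curvature on a noncompact 3-manifold agree for a short time. No curvature bound at positive times is required.

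\textbf{F6. Surfaces.} A complete RF with nonnegative curvature on a surface has bounded curvature on compact sets of interior times. This follows from the lower area bound of \cite{CK} and \cite[Corollary 11.6]{P}; see \cite{CW}. If such a flow is ancient, noncompact and nonflat, then it is the cigar (\cite{DS}, \cite{Chu}; see \cite[Remark 1.3]{DHS}).

\textbf{F7. Total scalar curvature} (\cite{Pe}). On a complete 3-manifold with $\sec\ge0$ we have $\int_{B(p,\rho)}R\le C\rho$, with $C$ universal.

\section{The limit solutions}

\subsection{Collapsed limits and the virtual limit}\label{fukaya}

We recall Fukaya's local theory \cite{F}, as adapted to the RF in \cite{G}, \cite[\S3]{CGL} and \cite[\S5]{L}. On a connected region where the curvature is bounded, we pull the flows back by exponential maps. The limits are RFs on 3-balls, called \emph{local models}. Each carries a local Lie group of isometries which does not depend on time, and the quotients form the Gromov-Hausdorff limit $X$. The Lie algebra $\mathfrak g$ of the local group is nilpotent and locally constant over $X$. Geodesics of $X$ lift to geodesics orthogonal to the orbits. Curvatures of the limit are those of the local models.

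The sequence \emph{collapses} if the injectivity radius tends to zero at one point of the region, and hence at all. In that case every orbit has positive dimension \cite[\S3.2]{CGL}.

We use the following result of \cite[\S5]{CGL}. Suppose that a collapsing sequence has bounded geometry, that its ages tend to infinity, and that its limit is noncompact and nonflat. Then every local model is the product of an interval and a piece of one complete RF with positive curvature on $\mathbb R^2$, called the \emph{virtual limit}.

\begin{proposition}\label{class}
Suppose that a collapsing sequence has bounded geometry on $(\alpha,\beta)$ and that its ages tend to infinity. Then the limit satisfies (\ref{harnack}).

If $\alpha=-\infty$, $\beta=0$ and $X$ is noncompact, then the limit has bounded curvature and extends to time $0$. If it is also nonflat, then its local models are pieces of the product of a cigar and a line. In this case $R$ has exactly one critical point $o\in X$. This point is the maximum, $\nabla^2R$ has two negative eigenvalues there, and the spheres about $o$ have uniformly bounded diameters.
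\end{proposition}

\begin{proof}
If $X$ is compact, Hamilton's maximum principle proof for compact manifolds applies without change, because the quantities in it are invariant under the local groups. If the limit is flat at one time, then it is flat at earlier times by the strong maximum principle. It is flat at later times by F5, applied to its pullback to $\mathbb R^3$ by the exponential map. In the remaining case there is a virtual limit, and (\ref{harnack}) follows from F6 and F4.

If $\alpha=-\infty$, the virtual limit is the cigar. By completeness we may follow a radial geodesic until it reaches a point $o$ on the axis. The orbit of $o$ lies in the axis and has positive dimension. Hence all minimal geodesics from $o$ are radial, and every sphere about $o$ is contained in the image of a circle of the cigar. The assertions follow.
\end{proof}

\subsection{Noncollapsed limits}

A complete RF with nonnegative curvature on a 3-manifold can have unbounded curvature \cite{CW}. So F4 does not apply directly to our limits, and we need the following substitute.

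\begin{proposition}\label{noncol}
Suppose that a sequence is bounded at bounded distance on $(\alpha,\beta)$, that it does not collapse, and that its ages tend to infinity. Then it has bounded geometry, and its limit satisfies (\ref{harnack}).
\end{proposition}

\begin{proof}
\textbf{Step 1}: Distances shrink by a bounded factor. Fix a compact interval $J$, on which $\vol B_s(p_i,1)\ge v>0$. We find $\theta=\theta(v)>0$ such that, for large $i$,
\begin{equation}\label{half}
d_s(p_i,x)=d\quad\Longrightarrow\quad d_{s'}(p_i,x)\ge d/2\quad\text{for }s'\in[s,s+\theta]\cap J,
\end{equation}
uniformly for $s\in J$ and for $d$ in any compact subset of $[2,\infty)$. On the balls involved $\sec\ge-o(1)$, so lengths and volumes are nonincreasing up to a factor $1+o(1)$. We may use F7 there, since it holds on the limits of the time slices.

Let $V=\vol B_s(p_i,3d)$. Volume comparison centered at $x$ gives $V\ge cvd$. The sets $B_s(p_i,d/10)$ and $B_s(x,d/10)$ have volume at least $cV$ at time $s$. By F7 they lose volume at a rate at most $Cd$. For small $\theta$ they therefore contain subsets $U_1,U_2$ of at least half their volume, on which the volume element stays above a third of its value at time $s$.

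Average the distance over $U_1\times U_2$, using the volume at time $s$. By the segment inequality \cite[Theorem 2.11]{CC} and F7, this average decreases at a rate at most
\[
\frac{Cd}{V}\int_{B_{s'}(p_i,4d)}|Rc|\le\frac{Cd^2}V\le\frac{Cd}v.
\]
For small $\theta$, some pair is thus still $3d/4$ apart at time $s'$. This gives (\ref{half}). Iterating, we obtain a constant $C_J$ such that
\begin{equation}\label{incl}
B_{s''}(p_i,\rho)\subset B_{s'}(p_i,C_J\rho)
\end{equation}
for $s'\le s''$ in $J$, each $\rho\ge1$, and large $i$. Bounded geometry follows, and (\ref{incl}) passes to the limit $(M,g(s),p)$.

\textbf{Step 2}: Reduce to positive curvature. Suppose that a sectional curvature vanishes at some time. By the strong maximum principle \cite{H86}, the universal cover is the product of a surface flow and a line on time intervals arbitrarily close to $\alpha$. By F6 and F5 it remains such a product, and F4 applies. We may thus assume that $Rm>0$ and that $M$ is noncompact.

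\textbf{Step 3}: An inequality for the negative part of the Harnack quadratic. Fix $s_0\in(\alpha,\beta)$ and put $t=s-s_0$. In the conventions of \cite{H93}, let
\begin{gather*}
P_{abc}=\nabla_aR_{bc}-\nabla_bR_{ac},\qquad M_{ab}=\nabla_cP_{cab}+R_{acbd}R_{cd}+\frac{R_{ab}}{2t},\\
Z(U,W)=M_{ab}W_aW_b+2P_{abc}U_{ab}W_c+R_{abcd}U_{ab}U_{cd}.
\end{gather*}
Let $U^*$ be the 2-form determined by
\begin{equation}\label{star}
R_{abcd}U^*_{cd}+P_{abc}W_c=0.
\end{equation}
Then $Z(U,W)=N(W,W)+Rm(U-U^*,U-U^*)$ for a smooth symmetric 2-tensor $N$. Let $\nu=\max\{0,-\lambda_{\min}(N)\}$. We must show that $\nu=0$.

At a point where $\nu>0$, let $W$ be a unit eigenvector for $-\nu$ and let $U=U^*$. Extend $W$ and $U$ so that at this point
\begin{gather*}
\nabla W=0,\qquad (D_t-\Delta)W=W/t,\qquad (D_t-\Delta)U=0,\\
\nabla_aU_{bc}=\tfrac12\big(R_{ab}+\tfrac1{2t}g_{ab}\big)W_c-\tfrac12\big(R_{ac}+\tfrac1{2t}g_{ac}\big)W_b.
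\end{gather*}
Hamilton's formula \cite[\S4]{H93}, whose final square term vanishes by (\ref{star}), gives
\begin{align*}
\square Z={}&2R_{acbd}M_{cd}W_aW_b-2P_{acd}P_{bdc}W_aW_b\\
&+8R_{adce}P_{dbe}U_{ab}W_c+4R_{aecf}R_{bedf}U_{ab}U_{cd}.
\end{align*}
He shows there that the right side is a sum of squares for any coefficients which define a nonnegative quadratic form. Applying this with $M_{ab}-N_{ab}$ in place of $M_{ab}$, we get
\[
\square Z\ge2R_{acbd}N_{cd}W_aW_b\ge-2\nu Rc(W,W)\ge-\nu R.
\]
Put $Y_a=\nabla_a(U^*-U)$. Then $\square\big(N(W,W)\big)=\square Z+2\sum_aRm(Y_a,Y_a)$. The divergence of (\ref{star}), together with $\nabla_aR_{abcd}=P_{cdb}$, gives
\[
N_{bd}W_d=M_{bd}W_d+P_{cdb}U^*_{cd}=-R_{abcd}(Y_a)_{cd}.
\]
Hence $\nu^2\le CR\sum_aRm(Y_a,Y_a)$. The function $-N(W,W)/|W|^2$ touches $\nu$ from below, and the denominator contributes only the term $-2\nu/t$. Therefore
\begin{equation}\label{nu}
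\square\nu\le R\nu-c\,\nu^2/R
\end{equation}
in the barrier sense. Since $\nu$ is locally semiconvex, (\ref{nu}) also holds weakly.

\textbf{Step 4}: Integrate. We use the test function method familiar from semilinear equations with absorption. Fix $s_1>s_0$ and let $\Omega=B_{s_1}(p,2\rho)$. Put $\chi=\psi\big(d_s(\cdot,M\setminus\Omega)/\rho\big)$, where $\psi$ is smooth and nondecreasing, vanishes on $[0,\frac12]$, and equals $1$ on $[1,\infty)$. For $s\le s_1$ we have $\chi=1$ on $B_{s_1}(p,\rho)$. Since $Rc\ge0$, we also have $\partial_s\chi\le0$, and $\Delta\chi^4\le C\rho^{-2}\chi^2$ weakly.

The term $R\nu$ in (\ref{nu}) cancels against the evolution of the volume element. Using (\ref{incl}) and F7 in the last step,
\[
\frac d{ds}\int\nu\chi^4\le\int\Big(C\rho^{-2}\nu\chi^2-c\frac{\nu^2\chi^4}R\Big)\le C\rho^{-4}\int_\Omega R\le C'\rho^{-3}.
\]
Since $Rc>0$, the function $\nu$ vanishes on $\Omega$ for $s$ near $s_0$. Letting $\rho\to\infty$ gives $\nu=0$. Finally take the trace of $Z\ge0$ and let $s_0\to\alpha$.
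\end{proof}

\section{Solutions which are good at small scales}

The inductive hypothesis in the proof of Theorem \ref{main} is the following.

\begin{definition}
Condition $\mathbf{H}(A)$ holds on a time interval if every time $s$ in it has age at least $A$, and every admissible triple $(x,s,r)$ with $r\le1/2$ is $A$-good.
\end{definition}

This condition is preserved under magnification. From now on $A$ is larger than a universal constant.

\subsection{The curvature at a fixed point}

\begin{lemma}\label{heat}
Suppose that $Rc\le k/\tau$ on $B_{s-\tau}(x,\sqrt\tau)$ for $0<\tau\le\tau_0$. Let $c$ be a constant such that $u=R+c\ge0$ on $M\times[s-\tau_0,s]$. For $\tau\le\tau_0$ and $\eta\in(0,1)$ there is a point $x'$ with
\[
d_{s-\tau}(x,x')\le C(k)\sqrt\tau/\eta,\qquad(1-\eta)\,u(x',s-\tau)\le u(x,s).
\]
\end{lemma}

\begin{proof}
Let $d=d_{s-\tau}(x,\cdot)$. By F2, $\square d\ge-C/\min\{d,\sqrt\tau\}$. Hence $\square\sqrt{d^2+\tau}\ge-C/\sqrt\tau$. Let $m_\tau$ be the probability measure at time $s-\tau$ given by the conjugate heat kernel based at $(x,s)$. Then $\int d\,dm_\tau\le C\sqrt\tau$, so the ball in question has measure at least $1-\eta$. Since $\square u\ge0$, we also have $\int u\,dm_\tau\le u(x,s)$.
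\end{proof}

\begin{lemma}\label{line}
There is a universal $C_1$ with the following property. If $\mathrm H(A)$ holds at time $s$, $r\le1/2$ and $R(x,s)\le r^{-2}$, then $R(x,s-\tau)\le C_1r^{-2}$ for $0\le\tau\le Ar^2$.
\end{lemma}

\begin{proof}
For $\tau\ge r^2/A$ this is goodness. For smaller $\tau$ the triple $(x,s,\sqrt\tau)$ is admissible, hence good. So Lemma \ref{heat} applies, with a universal $k$, to $u=R+2\ge1$. It gives $x'\in B_{s-\tau/2}(x,C\sqrt\tau)$ with $u(x',s-\tau/2)\le4r^{-2}$.

Goodness of the same triple gives $|Rm|\le C'/\tau$ on $B_{s'}(x,2C\sqrt\tau)$ for $s'\in[s-2\tau,s-\tau/4]$. There $u$ solves $\square u=Vu$ with $0\le V=2|Rc|^2/u\le C''/\tau$. The linear parabolic Harnack inequality, applied in a bounded number of local covers, gives $u(x,s-\tau)\le C'''u(x',s-\tau/2)$.
\end{proof}

\begin{corollary}\label{large}
Suppose that $R(p_i,0)$ is bounded and that $\mathrm H(A_i)$ holds on $[-T_i,0]$, where $A_i,T_i\to\infty$. Then the sequence has bounded geometry on $(-\infty,0)$.
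\end{corollary}

\begin{proof}
It is bounded at bounded distance by goodness at $(p_i,0)$. A bound on $B_s(p_i,\rho)$ extends to earlier times by Lemma \ref{line}. It extends to later negative times because distances are almost nonincreasing.
\end{proof}

\subsection{Tips}

In the rest of this section, distances and curvatures refer to time $s$ unless another time is given. A set $U$ is \textbf{$A$-thin} if
\[
\inj(x)\cdot\max\{1,\sup\nolimits_UR\}^{1/2}\le1/A\qquad\text{for all }x\in U.
\]

\begin{definition}
Given $\Lambda$, a point $x$ is a \textbf{tip of size $\ell$} if

(T1) $R(x)\ge\ell^{-2}$, and $R\le\Lambda\ell^{-2}$ on $B(x,3\ell)$;

(T2) $\nabla R(x)=0$, and two eigenvalues of $\nabla^2R(x)$ are at most $-\ell^{-4}$;

(T3) $\diam S(x,\ell)\le\ell/40$.
\end{definition}

\begin{lemma}\label{tip}
There is a universal $\Lambda$ with the following property. Suppose that $A\ge\Lambda$ and that $\mathrm H(A)$ holds at time $s$. If $\rho\le1$, the ball $B(w,\rho)\ne M$ is $A$-thin, and $R(w)\ge\Lambda\rho^{-2}$, then $B(w,\rho/2)$ contains a tip of size at most $\rho/100$.
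\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $\Lambda\to\infty$. Start from $w$. As long as there is a point within distance $\frac18\sqrt{\Lambda/R}$ of the current point at which $R$ is more than four times as large, move to it. This ends at a point $w'$ with $R(w')=r^{-2}\ge\Lambda\rho^{-2}$ and
\[
R\le4r^{-2}\quad\text{on }B(w',\sqrt\Lambda\,r/8)\subset B(w,\rho/4).
\]
Dilate at scale $r$. By Lemma \ref{line} and Shi's estimates we get a limit on $(-\infty,0]$. It is nonflat, collapsed and noncompact, so it is described by Proposition \ref{class}. In particular $R$ has local maxima $x$ converging to $o$. For a sufficiently large fixed $\ell$, these points eventually satisfy (T1)--(T3) in the dilated metric. Since $\rho/r\to\infty$, this is a contradiction.
\end{proof}

\subsection{The tube behind a tip}

Fix this $\Lambda$ and put $L=2500$. By Lemma \ref{line} there is a universal $\tau_*>0$ with the following property. If $a$ is small and $R(x,s)\le400\Lambda a^{-2}$, then lengths at $x$ change by a factor of at most $1.1$ during $[s-\tau_*a^2,s]$.

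\begin{proposition}\label{tube}
There is a universal $\Gamma$ with the following property. Suppose that $A\ge\Gamma$, that $\mathrm H(A)$ holds on $[s-1,s]$, and that $B(p,d_1)$ is $A$-thin. Put $f=d(p,\cdot)$. Let $x$ be a tip of size $\ell$, let $\gamma$ be a unit speed minimal geodesic from $x$ to $p$, and suppose
\begin{equation}\label{elig}
f(x)+\ell\le d_1,\qquad \ell\le a\le\min\{1,f(x)\}/\Gamma.
\end{equation}
Then:

(a) $\diam S(x,a)\le a/10$;

(b) $R\le100\Lambda a^{-2}$ on $S(x,a)$;

(c) if $a\ge\Gamma\ell$, then some point of $\overline{B_s(x,a)}$ is at distance $100La$ from $\gamma(a)$ at time $s-\tau_*a^2$.
\end{proposition}

\begin{proof}
Call $(x,\ell,a)$ \emph{eligible} if it satisfies (\ref{elig}).

\textbf{Step 1}: Thin tubes have bounded curvature. Let $(x,\ell,a)$ be eligible, and assume (a) for all eligible triples with last entry at most $0.99a$. By this assumption, (T3) and the triangle inequality,
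\begin{equation}\label{eighth}
\diam S(x,a')\le a'/8\qquad\text{for }\ell\le a'\le a.
\end{equation}
We claim that
\begin{equation}\label{quad}
R\le100\Lambda a'^{-2}\quad\text{on }\overline{B(\gamma(b),a'/8)}\qquad\text{for }\ell\le a'\le a,\ \ a'\le b\le f(x)/3.
\end{equation}
If this fails at $w$, apply Lemma \ref{tip} to $B(w,a'/10)\subset B(p,d_1)$. We get a tip $x'$ of size $\ell'\le a'/1000$ within distance $a'/5$ of $\gamma(b)$. The triple $(x',\ell',a'/2)$ is eligible, so $S(x',a'/2)$ has diameter at most $a'/20$. But $\gamma$ meets this sphere on both sides of $\gamma(b)$, at points at least $3a'/5$ apart. This proves (\ref{quad}).

By (\ref{eighth}) and (\ref{quad}), $R\le100\Lambda a'^{-2}$ on $S(x,a')$. Thus (b) holds once (a) is known for all eligible triples.

\textbf{Step 2}: Take a limit. Suppose that the proposition fails along a sequence with $\Gamma\to\infty$. If (a) fails, choose a triple violating it whose last entry is at most $1.01$ times the infimum of such entries. This infimum is positive by (T1). If (a) always holds, choose a triple violating (c). In either case Step 1 applies. Dilate so that $a=1$ and $s=0$, and take $w=\gamma(1)$ as base point. Corollary \ref{large} gives a collapsed limit $X$ on $(-\infty,0)$.

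The balls $B_0(\gamma(j),1/8)$, for integers $1\le j\le\Gamma/3$, are disjoint. By (\ref{quad}) each of them contains a ball of radius $1/16$ at time $-\tau_*$. Their number tends to infinity, so $X$ is noncompact. By Proposition \ref{class}, the limit satisfies $R\le C_2$ for some $C_2$, and it extends to time $0$. On any ball about $w$, or region connected to $w$, where the curvature at time $0$ is bounded, Lemma \ref{line} shows that the convergence holds up to time $0$.

\textbf{Step 3}: The case where $\ell$ stays away from $0$. Then it is (a) which fails. The curvature is bounded on $B_0(x,\max\{1,3\ell\})$. By (T1) and (T2), the limit is nonflat and $x$ converges to $o$. By (T3) and Toponogov's theorem in $X$, we have $\diam S(o,a')\le a'/40$ for $a'\ge\ell$. Take $a'=\max\{\ell,0.98\}$. Minimal geodesics between points of $S(o,a')$ lie in the region of convergence. Hence
\[
\diam S(x,1)\le\tfrac1{40}+0.04+o(1)<\tfrac1{10},
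\]
a contradiction.

\textbf{Step 4}: The case $\ell\to0$. Fix $\varepsilon\in(0,1]$ and $\sigma>0$, and let $D_\varepsilon=\overline{B_0(x,\varepsilon)}$. We claim that at time $-\sigma$ the sets $D_\varepsilon$ do not stay within bounded distance of $w$.

If they did, the same would be true at every later negative time. Then $R\le C_2+1$ on $D_\varepsilon$ at time $-\sigma'$, for each fixed $\sigma'\in(0,\sigma)$ and all large indices. By Step 1 and Lemma \ref{line}, $R\le C(\varepsilon)$ on $\partial D_\varepsilon\times[-\sigma',0]$. Choose $\sigma'$ small in terms of $C_2$ and $C(\varepsilon)$. The maximum principle for $\square R\le C(R+2)^2$ on $D_\varepsilon\times[-\sigma',0]$ then bounds $R(x,0)$. This contradicts $R(x,0)\ge\ell^{-2}$ and proves the claim.

Since $D_1$ is connected, the claim with $\varepsilon=1$ and $\sigma=\tau_*$ gives (c).

To get (a), take $\varepsilon$ small and $\sigma\ll\varepsilon^2$. At time $-\sigma$ the set $\partial D_\varepsilon$ has diameter at most $\varepsilon$ and lies within distance $2$ of $w$. It separates the ball of radius $1/16$ about $w$ from a point of $D_\varepsilon$ at distance $10$ from $w$. Pass to the limit, and then let $\varepsilon\to0$. In $X$ at time $0$ we find two distinct points $q,q'$ such that every point of a ball about $w$ is joined to $q$ by a minimal geodesic through $q'$. Geodesics do not branch, so $X$ is 1-dimensional.

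By (\ref{eighth}), every minimal geodesic from $x$ is within $a'/8$ of $\gamma$ at each parameter $a'\in[\ell,1]$. In a 1-dimensional space it must have the same limit as $\gamma$. Hence $\diam S(x,0.98)\to0$ and $\diam S(x,1)\le0.04+o(1)$. So neither (a) nor (c) fails, a contradiction.
\end{proof}

\section{Bounded curvature at bounded distance}

In this section $(M_i,g_i(s),p_i)$ is a sequence of solutions and $I$ is an open interval. We assume that $R(p_i,\cdot)$ is bounded on compact subsets of $I$. We also assume that, for each compact $J\subset I$ and large $i$, condition $\mathrm H(A)$ holds on $[s-1,s]$ for all $s\in J$. Here $A\ge A_0$, a universal constant.

\subsection{Excluding a first singular point}

\begin{proposition}\label{bcbd}
If the sequence collapses at $p_i$, or if its ages tend to infinity, then it is bounded at bounded distance on $I$.
\end{proposition}

\begin{proof}
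Let $d(s)$ be the supremum of the $\rho$ such that $R$ is bounded on the balls $B_{s'}(p_i,\rho)$ for $s'$ in some neighborhood of $s$. This function is lower semicontinuous, and it is positive by goodness at $p_i$ at slightly later times. We must show that $d\equiv\infty$. If the sequence does not collapse, this follows from F3. So assume that it collapses, and that $d(s_1)<\infty$ for some $s_1$.

\textbf{Step 1}: Choose a singular point with a regular future. Take $s_0>s_1$ in $I$, and an affine function $h$ of slope $-V<0$ with $0<h(s_0)<d(s_0)$ and $h(s_1)>d(s_1)$. Let $s_*$ be the last time in $[s_1,s_0]$ at which $d\le h$, and put $d_*=d(s_*)$. Then
\begin{equation}\label{cone}
d(s_*+\sigma)>d_*-V\sigma\qquad\text{for small }\sigma>0.
\end{equation}
There are points $(z_i,s_i)$ with
\[
s_i\to s_*,\qquad d_{s_i}(p_i,z_i)\to d_*,\qquad R(z_i,s_i)\to\infty.
\]
We now replace $p_i$ by the midpoint of a minimal geodesic from $p_i$ to $z_i$, halve $d_*$, and enlarge $V$. This preserves all of the above for times near $s_*$. If the limit is 1-dimensional, it ensures that only the end of $B_{s_*}(p,d_*)$ facing $z$ is singular.

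\textbf{Step 2}: Find small tips. Fix a small $\varepsilon>0$. Let $s=s_*+\sigma$, with $\sigma$ small depending on $\varepsilon$, and define the depth of a point by
\[
e=d_*-V\sigma-d_s(p_i,\cdot).
\]
We claim that for large $i$ there is a point with $\sqrt\sigma\le e\le\varepsilon$ and $R\ge\Lambda e^{-2}$ at time $s$.

Suppose not, and let $U=\{e\ge\sqrt\sigma\}$. On $\{e\ge\varepsilon\}$ the curvature is bounded near time $s_*$, independently of $\sigma$. So lengths there change by a factor $1+O(\sigma)$ during $[s_i,s]$. On the rest of $U$, Lemma \ref{line} shows that they change by a factor of at most $\exp(C\sigma e^{-2})$. Hence every path from $p_i$ to $\partial U$ has length at time $s_i$ at least
\[
d_*-\sqrt\sigma-\int_{\sqrt\sigma}^\infty C\sigma e^{-2}\,de-O(\sigma)\ge d_*-C'\sqrt\sigma,
\]
with $C'$ universal. Also $z_i\notin U$, since $R$ is bounded on $U\times[s_i,s]$. So a minimal geodesic from $p_i$ to $z_i$ at time $s_i$ meets $\partial U$ at a point $w$ with $d_{s_i}(w,z_i)\le2C'\sqrt\sigma$. The triple $(w,s,\sqrt{\sigma/\Lambda})$ is admissible. If $A_0$ is large, its goodness bounds $R(z_i,s_i)$. This contradiction proves the claim.

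By (\ref{cone}) the ball $B_s(p_i,d_*-V\sigma)$ is $A$-thin for large $i$. Apply Lemma \ref{tip} at the point just found, with $\rho=e$. We conclude that for every small $\sigma$ there are tips at time $s_*+\sigma$ which satisfy the first condition in (\ref{elig}), with $d_1=d_*-V\sigma$.

Let $X$ be the limit of these balls, and let $x(\sigma)\in X$ and $\ell(\sigma)>0$ be the limits of the tips and their sizes. Since $\varepsilon$ is arbitrary, we may arrange that
\[
\ell(\sigma)\to0,\qquad d_{s_*+\sigma}(p,x(\sigma))\to d_*\qquad\text{as }\sigma\to0.
\]

\textbf{Step 3}: Define a measure on $X$. The dimension of $X$ is $1$ or $2$, and does not depend on $\sigma$.

If it is $2$, all orbits are 1-dimensional. Then $X$ is an orbifold, and by O'Neill's formula it inherits the lower curvature bounds of the local models. Let $\mu_s$ be its area.

If it is $1$, the generic orbits are 2-dimensional. The orbit of $x(\sigma)$ is 1-dimensional by (T2), so $x(\sigma)$ is an endpoint of the interval $X$. Its isotropy algebra is spanned by a rotation field $K$, which we normalize so that its flow has period $2\pi$. The algebra $\mathfrak g$ is 2-dimensional and nilpotent, hence abelian, and $K$ continues along $X$ up to sign.

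The compact segment from $p$ to $x(\sigma)$ has bounded curvature for times near $s_*+\sigma$, and the local groups do not depend on time. So the same orbit is an endpoint at nearby times. By the last part of Step 1, all the points $x(\sigma)$ lie on the same side of $p$. It follows that $x(\sigma)$, and therefore $\pm K$, is independent of $\sigma$. Let $\mu_s$ be $|K|$ times arclength. If $u$ is the distance from a point of $X$, then
\[
|K|\,\partial_u|K|=\nabla^2u(K,K).
\]
By Hessian comparison, $|K|$ obeys the same comparison inequality along minimal geodesics as the area density of a surface in polar coordinates.

In both cases put $E(a)=\{a\le d_s(x(\sigma),\cdot)\le2a\}$, where $s=s_*+\sigma$. Write $\ell=\ell(\sigma)$. By (T1) and Proposition \ref{tube}(b), the curvature is at most $C\ell^{-2}$ on $B_s(x(\sigma),2\Gamma\ell)$. Comparison from $x(\sigma)$ gives
\begin{equation}\label{start}
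\mu_s(E(\Gamma\ell))\le C\ell^2,
\end{equation}
with $C$ independent of $\sigma$. In the 1-dimensional case this uses the normalization of $K$.

\textbf{Step 4}: The tube widens slowly. Fix a small $a_0\le\min\{1,d_*/2\}/(4L\Gamma)$, independent of $\sigma$. We claim that
\begin{equation}\label{growth}
\mu_s(E(La))\le L^{3/2}\mu_s(E(a))\qquad\text{for }\Gamma\ell\le a\le a_0.
\end{equation}
Let $s'=s-\tau_*a^2$. By Proposition \ref{tube}(b), lengths at times $s$ and $s'$ agree up to a factor $1.1$ on $\{a/2\le d_s(x(\sigma),\cdot)\le2La\}$. By (a), both $E(a)$ and $E(La)$ lie within distance $3La$ of $w=\gamma(a)$ at time $s'$. Goodness at $(w,s)$ gives $R\le Ca^{-2}$ on $B_{s'}(w,300La)$, so we may include this ball in the limit. By (\ref{pinch}), its sectional curvatures are at least $-(10^4La)^{-2}$ if $a_0$ is small enough.

Let $q$ be the point given by (c), and use polar coordinates about $q$ at time $s'$. The sets $E(a)$ and $E(La)$ lie between the radii $97La$ and $103La$. In this range the polar density increases by a factor of at most $2$ along any minimal geodesic. A minimal geodesic from $q$ which reaches $E(La)$ must first cross $E(a)$, along a length of at least $a/2$. It meets $E(La)$ along a length of at most $6La$. Hence
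\[
\mu_{s'}(E(La))\le24L\,\mu_{s'}(E(a)).
\]
Returning to time $s$ costs a factor of at most $1.1^4<2$. Since $48\le L^{1/2}$, we obtain (\ref{growth}).

\textbf{Step 5}: Conclusion. For small $\sigma$ choose $a=L^j\Gamma\ell\in[a_0/L,a_0]$, with $j$ a positive integer. By (\ref{start}) and (\ref{growth}),
\[
\mu_s(E(a))\le C(a_0/\ell)^{3/2}\ell^2\longrightarrow0\qquad\text{as }\sigma\to0.
\]
On the other hand, $E(a)$ contains the ball of radius $a/2$ about $\gamma(3a/2)$, and this ball lies in $B_s(p,d_*-a_0/L)$. On that region the limit flow is smooth through time $s_*$, and in the 1-dimensional case $K$ is a fixed nonzero Killing field. So the measure of the ball is bounded below independently of $\sigma$. This is a contradiction.
\end{proof}

\subsection{Points do not come in from infinity}

\begin{proposition}\label{geom}
If the ages tend to infinity, then the sequence has bounded geometry on $I$, and its limit satisfies (\ref{harnack}).
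\end{proposition}

\begin{proof}
By Propositions \ref{bcbd}, \ref{noncol} and \ref{class}, it remains to prove bounded geometry when the sequence collapses.

First, the limit of each time slice has bounded curvature. Otherwise Lemma \ref{tip} gives limits of tips, of size at most $1/100$, which go to infinity in a complete Alexandrov space of nonnegative curvature. Choose two of them, $x$ and $x'$, such that $d(p,x')\gg d(p,x)\gg1$ and their directions at $p$ are very close. Then the comparison angle at $x$ between $p$ and $x'$ is close to $\pi$. By Toponogov's theorem this contradicts (T3).

Now fix $s''\in I$. Let $\alpha$ be the infimum of the $s'\in I$ such that $R$ is bounded on $B_{s''}(p_i,\rho)\times[s',s'']$ for every $\rho$. By the first paragraph and Lemma \ref{line}, $\alpha<s''$. Suppose that $\alpha\in I$.

The sequence has bounded geometry on $(\alpha,s'')$. By Proposition \ref{class}, its limit satisfies $R\le C(\rho)/(s-\alpha)$ on $B_{s''}(p,\rho+2)$ at time $s$. Apply F2 with $r=\sqrt{s-\alpha}$ for $s$ near $\alpha$. Since $(s-\alpha)^{-1/2}$ is integrable, $B_{s''}(p,\rho)\subset B_s(p,\rho')$ with $\rho'$ independent of $s>\alpha$. By Proposition \ref{bcbd} the curvature is bounded on $B_s(p_i,\rho'+1)$ for $s$ near $\alpha$. Therefore $B_{s''}(p_i,\rho)\subset B_\alpha(p_i,\rho'+1)$ for large $i$.

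The first paragraph now bounds $R$ on these sets at time $\alpha$, by a constant independent of $\rho$. Lemma \ref{line} extends the bound to a fixed interval before $\alpha$, a contradiction. Bounds at times after $s''$ follow because distances are almost nonincreasing.
\end{proof}

\section{Singularity theory without noncollapsing}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $A\ge A_0$. Suppose that there are admissible triples $(y_i,t_i,r_i)$ which are not $A$-good, with $T_i=t_i/(4r_i^2)\to\infty$.

\textbf{Step 1}: Choose a smallest counterexample. Keep $T_i$ fixed. Suppose that some admissible triple $(y',t',r')$, with $r'\le r_i/2$ and $t_i-T_ir_i^2\le t'\le t_i$, is not $A$-good. Then replace $(y_i,t_i,r_i)$ by it, and repeat. In total the time decreases by at most a third. The process stops because each solution has bounded curvature, so that all sufficiently small scales are good.

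Dilate so that $t_i=0$ and $r_i=1$. Now the ages tend to infinity, $R(y_i,0)\le1$, and $\mathrm H(A)$ holds on every bounded subinterval of $(-\infty,0]$ for large $i$.

\textbf{Step 2}: The limit is ancient. Let $(\alpha,0)$ be the largest interval on whose compact subsets $R(y_i,\cdot)$ is bounded. By Lemma \ref{line}, $\alpha\le-A/4$. By Proposition \ref{geom} the sequence has bounded geometry on $(\alpha,0)$.

Suppose that $\alpha$ is finite, and put $s=\alpha+1$. The hypothesis of Lemma \ref{heat} holds at $(y_i,0)$ with $\tau_0=|s|$ and with $k$ independent of $i$. For small $\tau$ this follows from goodness, and for the other $\tau$ from Proposition \ref{bcbd}. By (\ref{pinch}) we may take $c=c_i\to0$. We get points $x_i$ at bounded distance from $y_i$ at time $s$, with $R(x_i,s)\le4$.

By Lemma \ref{line} and bounded geometry, $R(x_i,\cdot)$ is bounded on compact subsets of $(s-A/4,0)$. Apply Proposition \ref{geom} with base points $x_i$. It shows that $R(y_i,\cdot)$ is bounded on compact subsets of the same interval, contrary to the definition of $\alpha$. So $\alpha=-\infty$.

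\textbf{Step 3}: The estimate. The limit satisfies (\ref{harnack}) with $\alpha=-\infty$. By Lemma \ref{line}, $R(y,s)\le4C_1$ for $s$ near $0$. Hence
\begin{equation}\label{crude}
R(x,s)\le4C_1\exp\frac{d_s(x,y)^2}{2|s|}.
\end{equation}
Fix $\eta\in(0,1)$. For small $\tau$, Lemma \ref{heat} gives a point $x_\tau$ of the limit with
\[
d_{-\tau}(x_\tau,y)\le C\sqrt\tau/\eta,\qquad R(x_\tau,-\tau)\le(1-\eta)^{-1}.
\]
By (\ref{crude}), $R\le C(\eta)$ along a minimal geodesic from $x_\tau$ to $y$ at time $-\tau$. By (\ref{harnack}) the same bound holds on this curve at all earlier times. So $d_s(x_\tau,y)\to0$ as $\tau\to0$, for each fixed $s<0$. Apply (\ref{harnack}) with $(x',s')=(x_\tau,-\tau)$, and let first $\tau$ and then $\eta$ tend to $0$. This gives
\[
R(x,s)\le\exp\frac{d_s(x,y)^2}{2|s|}.
\]
Therefore $(y_i,0,1)$ is $A$-good for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limits}]
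By Theorem \ref{main}, the dilated solutions satisfy the hypothesis of Corollary \ref{large}, and the limit satisfies the stated bound. It has nonnegative curvature by (\ref{pinch}). If a subsequence does not collapse, it converges smoothly by Hamilton's compactness theorem. Otherwise Proposition \ref{class} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collapse}]
Take counterexamples with $w\to0$ and $K\to\infty$, dilated so that $r=1$ and $t=0$. All times in $[-2,0]$ have age at least $2$. By Theorem \ref{main}, condition $\mathrm H(A_0)$ holds on this interval after a further magnification by a universal factor. The sequence collapses at $y_i$. By Proposition \ref{bcbd} it is bounded at bounded distance on $(-1,0)$. Together with (\ref{pinch}) this contradicts $K\to\infty$.
\end{proof}

The limit in Theorem \ref{limits} can be flat even when $r_i^{-2}=R(y_i,t_i)$. This happens, for example, when $y_i$ lies far down the end of a cigar. Our last statement shows that a nonflat model is then present immediately nearby. It applies in particular to every Type IIb sequence of points in an immortal solution, and it is the form which the canonical neighborhood theorem takes in the presence of collapse.

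\begin{corollary}
Let $(y_i,t_i)$ be points of solutions with initial time $0$, and suppose that $t_iR(y_i,t_i)\to\infty$. Put $r_i=R(y_i,t_i)^{-1/2}$. After passing to a subsequence, one of the following holds.

(i) The complete ancient limit in Theorem \ref{limits} is nonflat.

(ii) There are points $y_i'$ with $d_{t_i}(y_i,y_i')/r_i\to0$ and $r_i^2R(y_i',t_i)\to\infty$. The dilations about $(y_i',t_i)$ at scale $R(y_i',t_i)^{-1/2}$ converge on $(-\infty,0]$ to a complete nonflat ancient limit with bounded nonnegative curvature.
\end{corollary}

\begin{proof}
Dilate so that $r_i=1$ and $t_i=0$. By Theorem \ref{main}, Lemma \ref{line} applies with $A\to\infty$. Suppose that $R$ is bounded on $B_0(y_i,\rho)$ for some $\rho>0$. Then it is bounded on a backward parabolic neighborhood of $(y_i,0)$. Shi's estimates give $R(y_i,s)\ge1/2$ for $s$ near $0$, so (i) holds.

Otherwise there are points $w_i$ and radii $\rho_i\to0$ with $d_0(y_i,w_i)\to0$ and $\rho_i^2R(w_i,0)\to\infty$. The selection in the proof of Lemma \ref{tip}, followed by Lemma \ref{line}, gives the points $y_i'$ of (ii).
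\end{proof}

\begin{thebibliography}{99}
\bibitem{B} R. Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow: introduction}, Geom. Topol. \textbf{22} (2018).

\bibitem{BA} R. Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow, A: Generalizations of Perelman's long-time estimates}, Geom. Topol. \textbf{22} (2018).

\bibitem{CW} E. Cabezas-Rivas and B. Wilking, \emph{How to produce a Ricci flow via Cheeger--Gromoll exhaustion}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem{CC} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996).

\bibitem{C} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

\bibitem{CXZ} B.-L. Chen, G. Xu and Z. Zhang, \emph{Local pinching estimates in 3-dim Ricci flow}, Math. Res. Lett. \textbf{20} (2013).

\bibitem{CGL} B. Chow, D. Glickenstein and P. Lu, \emph{Collapsing sequences of solutions to the Ricci flow on 3-manifolds with almost nonnegative curvature}, Math. Z. \textbf{254} (2006). Section numbers refer to the arXiv version of 2003.

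\bibitem{Chu} S.-C. Chu, \emph{Type II ancient solutions to the Ricci flow on surfaces}, Comm. Anal. Geom. \textbf{15} (2007).

\bibitem{CK} C. Croke and H. Karcher, \emph{Volumes of small balls on open manifolds: lower bounds and examples}, Trans. Amer. Math. Soc. \textbf{309} (1988).

\bibitem{DHS} P. Daskalopoulos, R. Hamilton and N. Sesum, \emph{Classification of ancient compact solutions to the Ricci flow on surfaces}, J. Differential Geom. \textbf{91} (2012).

\bibitem{DS} P. Daskalopoulos and N. Sesum, \emph{Eternal solutions to the Ricci flow on $\mathbb R^2$}, Int. Math. Res. Not. (2006).

\bibitem{F} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. \textbf{28} (1988).

\bibitem{G} D. Glickenstein, \emph{Precompactness of solutions to the Ricci flow in the absence of injectivity radius estimates}, Geom. Topol. \textbf{7} (2003).

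\bibitem{H86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986).

\bibitem{H93} R. Hamilton, \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. \textbf{37} (1993).

\bibitem{H99} R. Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. \textbf{7} (1999).

\bibitem{KL} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. \textbf{12} (2008).

\bibitem{L} J. Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. \textbf{339} (2007).

\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Pe} A. Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. \textbf{20} (2009).
\end{thebibliography}

\end{document}
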